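\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill $\Box$\par\medskip}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{{\bf 1}}

\begin{document}
\title{The distance exponent of critical long range percolation is smooth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the random graph on $\{0,1,\ldots,N\}^d$ in which neighboring nodes are
always joined and any other two nodes $x,y$ are joined with probability
$\approx\beta/|x-y|^{2d}$. Its diameter is of order $N^{\theta(\beta)}$.
No formula for the exponent is known. It was shown by B\"aumler to be
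continuous and strictly decreasing. We prove that, in every dimension, $\theta$ is
infinitely differentiable on $(0,\infty)$. Thus the exponent has no phase transition
of any finite order in $\beta$. In particular it has none at $d=1,\beta=1$,
where cut points disappear and percolation becomes possible.
\end{abstract}

\section{Introduction}

In long range percolation two nodes of $\Z^d$ at distance $r$ are joined by an edge
with probability about $\beta/r^s$. The model has been studied for two reasons.
In statistical physics it is an example with a phase transition in dimension one.
For $d=1,s=2$, an infinite component can exist if $\beta>1$ (Newman and Schulman
\cite{NS}) and cannot exist if $\beta\le1$ (Aizenman and Newman \cite{AN}), as long as
no edge has probability one. In the study of networks it is a model of a small world,
close to that of Kleinberg \cite{Kl}. There neighboring nodes are always joined,
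and one asks about distances.

The study of the diameter $D(N)$ of a cube with side $N$ was started by Benjamini and
Berger \cite{BB} and by Coppersmith, Gamarnik and Sviridenko \cite{CGS}.
The diameter is bounded for $s<d$ \cite{BKPS}, is of order $\log N/\log\log N$ for $s=d$
\cite{CGS}, is polylogarithmic for $d<s<2d$ \cite{Bi}, and is linear for $s>2d$
\cite{Be}. In these regimes the rate of growth does not depend on $\beta$.

The case $s=2d$ is different. In \cite{CGS} the diameter was bounded from above by a
power of $N$ smaller than one. A polynomial lower bound was obtained from cut points when
$d=1$ and $\beta<1$, and this range was listed as a regime of its own. That paper asked
for the limit of $\log D(N)/\log N$. Ding and Sly \cite{DS} for $d=1$, and B\"aumler
\cite{Ba1} for all $d$, proved that the limit $\theta(\beta)$ exists and lies in $(0,1)$.
(See \cite{BH} for such exponents in more general one-dimensional models.)
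Ding, Fan and Huang \cite{DFH} constructed the scaling limit of the metric.
The closest work to ours is that of B\"aumler \cite{Ba2}. He proved that $\theta$ is
continuous and strictly decreasing, and that $\theta(\beta)=1-\beta+o(\beta)$ as
$\beta\to0$ when $d=1$. Finding $\theta$ is named as a major open problem in both
\cite{Ba2} and \cite{DFH}. These results leave open whether $s=2d$ is one phase or
several, that is, whether $\theta$ has singular points. For $d=1$ the value
$\beta=1$ is an obvious candidate.

In this work we show that $\theta$ is infinitely differentiable at every $\beta>0$, in
every dimension. Regularity of this kind is usually out of reach for quantities defined by
shortest paths, because higher derivatives are governed by near ties between competing
paths. For the time constant of supercritical percolation, for example, Lipschitz
continuity is already a substantial theorem \cite{CD}. Lawler, Schramm and Werner
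\cite{LSW} proved that Brownian intersection exponents are analytic by treating them as
eigenvalues of linear operators, but no such description of $\theta$ is available.
Our method does not estimate derivatives at all. We show that on each interval of length
$\delta$ the exponent is within any given power of $\delta$ of a polynomial of bounded
degree.

\section{Model and the main result}

Let $|\cdot|$ be the Euclidean norm, let $\|\cdot\|$ be the maximum norm, and let
$B(z,r)=\{x\in\R^d:\|x-z\|\le r\}$. Nodes $x,y\in\{0,\ldots,N\}^d$ are joined with probability
$1$ if $\|x-y\|=1$, and otherwise independently with probability
$1-\exp(-\beta/|x-y|^{2d})$. The choice of norms is that of \cite{Ba1,Ba2}. For $d=1$
this is exactly the model of \cite{CGS}. Let $D(N)$ be the diameter. By \cite{DS,Ba1}
there is $\theta(\beta)\in(0,1)$ such that $D(N)/N^{\theta(\beta)}$ and its reciprocal are
tight. The exponent is the same for all edge probabilities of the form
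$\beta|x-y|^{-2d}+O(|x-y|^{-2d-1})$.

\begin{theorem}\label{main}
For every $d\ge1$ the function $\beta\mapsto\theta(\beta)$ is infinitely differentiable
on $(0,\infty)$.
\end{theorem}

Here is the idea. Let $\beta$ vary in an interval of length $\delta$. Call a function of
$\beta$ \emph{nearly polynomial} if, for each $K$, it is within $\delta^K$ of a polynomial
whose degree does not depend on $\delta$. The law of a region with far fewer than
$1/\delta$ edges is nearly polynomial. Suppose that a larger region is assembled from $n$
independent pieces, whose laws are nearly polynomial and vary by at most $\delta^c/n$.
Expand the product of these laws. Only terms with boundedly many varying factors matter,
so the law of the larger region is nearly polynomial too. A bounded number of such steps
reaches any size $N=\delta^{-K}$.

Three facts are needed to carry this out. A cube of side $N$ must determine $\theta$ up to
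$N^{-c}$ (Section \ref{s:dil}). The law of a piece must vary little in a norm which
behaves well under products (Section \ref{s:dev}). Shortest paths must be confined to
separated pieces with few entrances (Section \ref{s:loc}). All three rest on a local
configuration that we call a gate (Section \ref{s:gate}).

Throughout the paper we fix $\beta_0>0$ and prove smoothness near $\beta_0$. We set
\[
\theta_0=\theta(\beta_0),\qquad \kappa=\tfrac12\min(\theta_0,1-\theta_0),\qquad
\alpha=\kappa/4 .
\]
Unless stated otherwise, the positive constants $c,C$, and those in $O(\cdot)$ and
$\Theta(\cdot)$, depend only on $d$ and $\beta_0$. They may change from line to line.
Cubes are closed and parallel to the axes, $Q_r=[0,r]^d$, and $\1=(1,\ldots,1)$.
For a signed measure, $\|\cdot\|$ is the total variation norm.

\section{A continuous model}\label{s:cont}

\subsection{Definition}

We work with a variant of the continuous models of \cite{DS,BL}.
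Let $\beta\in[\beta_0/2,2\beta_0]$ and $\tau\in[0,1]$. Let $\omega$ be a Poisson process of
unordered pairs in $\R^d$, in which the mean number of pairs between disjoint sets $A,A'$
is $\beta\int_A\int_{A'}|x-y|^{-2d}dxdy$. Its law is invariant under translations and
dilations. The pairs $e$ of length $|e|>1$ are called \emph{edges}. Each endpoint $z$ of
an edge $e$ carries an independent mark $U_z$, uniform on $[0,1]$, and a \emph{toll}
\[
t_z=\tfrac12+\tau|e|^{\alpha}U_z .
\]
A \emph{path} $\gamma$ is a finite sequence of walks along polygonal lines and jumps along
edges, with no edge used twice. Its cost $|\gamma|$ is the length walked plus both tolls of
each edge used. For a finite union of cubes $U$, let $D_U(x,y)$ be the least cost of a path
from $x$ to $y$ whose walks and endpoints lie in $U$. A minimizer is a \emph{geodesic of}
$U$, and $\max D_U$ is the \emph{diameter of} $U$. In a cube, pairs of length at most $1$
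would never be useful, so excluding them changes nothing.

Divide a cube into $n^d$ equal cubes of side at least $1$, and join two of them if they
touch or are linked by an edge. The resulting \emph{coarse graph} is the self-similar
lattice model of \cite{Ba1}. We use two known facts, each for one fixed $\beta$ and with
constants that depend on this $\beta$.

\begin{itemize}
\item[(F1)] \cite{Ba1} The expected diameter of the coarse graph is $O(n^{\theta(\beta)})$.
\item[(F2)] \cite{DFH} Let $d_n$ be the distance on $\R^d$ in which walks cost their length
and the pairs of $\omega$ longer than $1/n$ are crossed for free. The median $a_n$ of
$d_n(0,\1)$ is $\Theta(n^{\theta(\beta)-1})$. Every subsequence of $d_n/a_n$ has a further
subsequence which converges in probability, locally uniformly, to a continuous
pseudometric. In the limit each fixed $x$ is almost surely at positive distance from the
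complement of $B(x,1)$.
\end{itemize}

\subsection{Regular scales}

We need estimates which are uniform in $\beta$. We derive them from a finite-size
condition, and show in Section \ref{s:dil} that this condition propagates to all scales.

Let $\Delta(r)$ be the diameter of $Q_r$ and let $\lambda(r)=\E\Delta(r)$. Let $X(r)$ be the
least cost of a path from $B(0,r)$ to $\{\|x\|\ge2r\}$ which uses only edges of length at
most $\epsilon_0r$. We say that the scale $r$ is \emph{$m$-regular} if
\[
mM_0^{\kappa}\le\frac{\lambda(r)}{\lambda(r/M_0)}\le\frac{M_0^{1-\kappa}}{m},
\qquad \pr\{X(r)<mc_*\lambda(r)\}\le\frac{\eta_0}{m},
\]
and \emph{regular} if it is $1$-regular. Here $\eta_0=\eta_0(d)$ is a small constant, fixed
in the proof of Lemma \ref{basic}. The other constants come from the next lemma.

\begin{lemma}\label{start}
There are $\epsilon_0,c_*\in(0,1)$, an integer $M_0$ with $M_0^\kappa\ge4$, and $r_0\ge M_0$
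such that for $\beta=\beta_0,\tau=0$ every $r\ge r_0$ is $4$-regular.
\end{lemma}

\proof By (F1), $\lambda(r)\le Cr^{\theta_0}$. Tolls only increase costs, so (F2) and
scaling give $\lambda(r)\ge cr^{\theta_0}$. This gives the first condition for large $M_0$.

Let $A=B(0,1)$ and $A'=\{2\le\|x\|\le3\}$. Let $X_{n,\epsilon}$ be the $d_n/a_n$-distance from
$A$ to $A'$ after all pairs longer than $\epsilon$ are removed. By scaling it suffices to
find $k\ge2$ with $\pr\{X_{n,1/k}<1/k\}\le\eta_0/4$ for all $n\ge k$. Suppose that for each
$k$ this fails for some $n_k\ge k$, and pass to a subsequence as in (F2).

Fix $\epsilon<1$. With positive probability no pair longer than $\epsilon$ has an endpoint in
$B(0,2)$. This event is independent of the variables $X_{n,\epsilon}$, and on it
$X_{n,\epsilon}=d_n(A,A')/a_n$. Hence $X_{n_k,\epsilon}$ converges in probability. The limit
$X_\epsilon$ is a function of the pairs of length at most $\epsilon$, it increases as
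$\epsilon\downarrow0$, and $\pr\{X_\epsilon=0\}\ge\eta_0/4$. By Kolmogorov's $0$--$1$ law, almost
surely $X_\epsilon=0$ for all $\epsilon$. So $d_{n_k}(A,A')/a_{n_k}\to0$ in probability.

On the other hand, by (F2) we can cover $A$ by finitely many small cubes, each of which is
at $d_{n_k}/a_{n_k}$-distance at least $c$ from $A'$ with probability at least $1/2$ for
large $k$. These events are decreasing. By Harris' inequality their intersection has
probability bounded below, a contradiction. \qed

From here to the end of Section \ref{ss:lln} we assume that all scales in $[r_0,n]$ are
regular. The constants do not depend on $n,\beta,\tau$.

\begin{lemma}\label{basic}
Let $1\le r'\le r\le n$, $1\le\ell\le\epsilon_0n$ and $k\ge2$.
\begin{enumerate}
\item $c(r/r')^{\kappa}\le\lambda(r)/\lambda(r')\le C(r/r')^{1-\kappa}$.
\item $\pr\{\Delta(r)>t\lambda(r)\}\le2e^{-ct}$ for all $t>0$.
\item With probability at least $1-Ce^{-ck}$, every path from $B(0,\ell)$ to the complement
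of $B(0,k\ell)$ with edges of length at most $\ell$ costs at least $ck\lambda(\ell)$.
\end{enumerate}
\end{lemma}

\proof The diameter of a connected union of cubes is at most the sum of their diameters.
So $\lambda(r)\le C\lambda(r')$ when $r'\le r\le M_0r'$. Also $\lambda=\Theta(1)$ on $[1,r_0]$.
Together with regularity this gives part 1.

Let $u(r)$ be the least $u$ with $\E e^{\Delta(r)/u}\le2$. If $u'\ge3u(r)$ and
$Y=\Delta(r)/u'$, then
\[
\E e^Y-1\le\E Ye^Y\le(\E Y)^{1/2}(\E e^{3Y})^{1/2}\le(2\lambda(r)/u')^{1/2}.
\]
The variable $\Delta(M_0r)$ is at most a sum of $M_0^d$ independent copies of $\Delta(r)$.
Therefore $u(M_0r)\le3u(r)+C\lambda(r)$. Since $\lambda(M_0r)\ge4\lambda(r)$ when $M_0r$ is
regular, $u/\lambda$ stays bounded. This is part 2.

For part 3 we may assume that $r=\ell/\epsilon_0\ge r_0$ and that $k$ is large. Tile $\R^d$ by
the cubes $B(x,r)$, $x\in2r\Z^d$. Call a tile slow if the translate of $X(r)$ centered at
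$x$ is at least $c_*\lambda(r)$. This depends only on the edges in $B(x,3r)$. The path meets
a self-avoiding chain of $k'=\lfloor ck\rfloor$ touching tiles which starts at the origin,
and there are at most $3^{dk'}$ such chains. Each chain contains $c(d)k'$ tiles whose cubes
$B(x,3r)$ are disjoint. If $\eta_0(d)$ is small then, with probability $1-Ce^{-ck}$, in every
chain half of these tiles are slow. The path pays $c_*\lambda(r)$ near each slow one. \qed

\section{Gates}\label{s:gate}

A gate is a configuration around a point $z$ which forces every geodesic leaving $z$ to go
through a small independent piece of the environment. We show that gates occur at a
positive fraction of scales.

\subsection{Independence across scales}

Fix $z$. The \emph{span} of an edge $\{x,y\}$ is the interval with ends $\|x-z\|$ and
$\|y-z\|$. The edge is \emph{steep} if the ratio of these ends exceeds a large number
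$\Gamma$. Let $N_i$ be the number of steep edges whose span meets $[8^i,6\cdot8^i]$.
For $0<g<d$ and $\eta>0$ we can choose $\Gamma$ so that for every finite $I\subset\Z$
\begin{equation}\label{steep}
\E\,8^{\,g\sum_{i\in I}N_i}\le e^{\eta|I|}.
\end{equation}
Indeed, for $t\ge1$ the edges with span $[e^s,e^{s+t}]$ have intensity at most
$Ce^{-dt}\,ds\,dt$. Such a span meets at most $t/\log8+2$ of the intervals, and it meets none
unless $s$ lies in a set of measure $(t+2)|I|$. So the logarithm of the left side is at most
$C|I|\int_{\log\Gamma}^\infty(t+2)e^{(g-d)t}dt$.

Let $A(z,r)=\{x:r\le\|x-z\|\le6r\}$. An edge is \emph{crossing} if its span meets $(2r,5r)$.
The scale $r$ is \emph{clear} if all crossing edges have both endpoints in $A(z,r)$.

\begin{lemma}\label{many}
Let $I$ be a finite set of positive integers. For $i\in I$ let ${\cal A}_i$ be an event of
probability at least $p$, determined by the edges inside $A(z,8^i)$. With probability at
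least $1-Ce^{-c|I|}$ there are at least $c|I|$ indices $i\in I$ for which $8^i$ is clear and
${\cal A}_i$ occurs. Here $c,C$ also depend on $p$.
\end{lemma}

\proof Take $g=1/2,\eta=1/10$ in (\ref{steep}). Choose $I'\subset I$ with $|I'|\ge c|I|$ such
that the intervals $[8^i/\Gamma,6\Gamma8^i]$, $i\in I'$, are disjoint. With probability
$1-e^{-c|I'|}$ we have $N_i=0$ for half of $I'$. Consider the event that ${\cal A}_i$ occurs
and that all crossing edges which are not steep lie inside $A(z,8^i)$. It has probability at
least $cp$. For $i\in I'$ these events are independent of each other and of the steep
edges. \qed

We divide $A(z,r)$ according to the value of $\|x-z\|/r$. The two \emph{shells} correspond to
$[1,2]$ and $[5,6]$, the two \emph{walls} to $(2,3)$ and $(4,5)$, and the \emph{middle} to
$[3,4]$. The walls and the middle together form the \emph{zone}.

Below, $r$ is at least a large constant and at most $n$. Choose $C_1$ so that with
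probability at least $c$ both shells have diameter at most $C_1\lambda(r)$. (For $d=1$ a
shell consists of two intervals, and we ask for an edge between them.) Call a set
\emph{thick} if every path in it which has edges of length at most $\epsilon r$, and whose
ends satisfy $\|x-y\|\ge r/4$, costs more than $(2C_1+2)\lambda(r)$. By Lemma \ref{basic} and
a union bound over starting cubes, all such paths in $A(z,r)$ cost at least
$c\epsilon^{-\kappa}\lambda(r)$, except with probability $C\epsilon^{-d}e^{-c/\epsilon}$. We fix
$\epsilon<1/10$ so that $A(z,r)$ is thick with probability at least $0.999$.

\begin{coro}\label{exit}
For each $\eta>0$ there is $t>0$ such that for all $1\le r\le n$, with probability at least
$1-\eta$, every path from $z$ to the complement of $B(z,r)$ costs at least $t\lambda(r)$.
\end{coro}

\proof Apply Lemma \ref{many} to the $k$ largest scales $8^i<r/6$. Let ${\cal A}_i$ say that
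$A(z,8^i)$ is thick and contains no crossing edge longer than $\epsilon8^i$. If $k$ is large
then, with probability $1-\eta$, this occurs at a clear scale, and the path costs at least
$c8^{-k}\lambda(r)$. For bounded $r$ the claim holds because each jump costs at least $1$. \qed

\subsection{Definition and properties of a gate}

Let $w=z+(7r/2,0,\ldots,0)$ and $W=B(w,r/2)$. This cube lies in the middle. We say that $z$
has a \emph{gate} at scale $r$ if $r$ is clear and the following hold, for small constants
$\sigma,\sigma'<1/10$.
\begin{itemize}
\item[(G1)] Both shells have diameter at most $C_1\lambda(r)$, and both walls are thick.
\item[(G2)] Exactly two crossing edges inside $A(z,r)$ are longer than $\epsilon r$. They are
$\{x,u\}$ and $\{v,y\}$, where $x$ is in the inner shell, $y$ is in the outer shell, and
$u,v\in B(w,\sigma r)$.
\item[(G3)] $W$ is thick, and $\sigma'\lambda(r)\le D_W(u,v)\le\lambda(r)$.
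\end{itemize}
The \emph{content} of the gate consists of the points $u,v$ and the marked edges inside $W$.
A geodesic of $W$ from $u$ to $v$ is a \emph{core}. A \emph{passage} is a path which jumps
from $x$ to $u$, goes to $v$ inside $W$ and jumps to $y$, or the reverse of such a path.

\begin{lemma}\label{gate}
The constants $\sigma,\sigma'$ and a constant $K_1$ can be chosen so that the following hold.
\begin{enumerate}
\item The event {\rm(G1)--(G3)} has probability at least $c$.
\item Condition on a gate and on everything except its content. Then $D_W(u,v)$ can be
coupled to agree, with probability at least $0.9$, with
\[
\xi=D_{B(u,K_1|u-v|)}(u,v),
\]
computed in an unconditioned process with $u,v$ independent and uniform in $B(w,\sigma r)$.
\item Suppose there is a gate and $U\supset B(z,6r)$. Let $\gamma$ be a path in $U$ with ends
outside the zone, whose cost exceeds the $D_U$-distance between its ends by at most $1$.
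If the ends lie on the same side of the zone, then $\gamma$ avoids the middle. Otherwise it
contains one passage and avoids the middle elsewhere.
\end{enumerate}
\end{lemma}

\proof By Corollary \ref{exit} and Lemma \ref{basic} we can choose $K_1$ so that, for
$1\le\rho\le n/K_1$, leaving $B(u,K_1\rho)$ from $u$ costs more than the diameter of
$B(u,\rho)$ with probability at least $0.99$.

Given (G2) and $x,y$, the points $u,v$ are independent, with densities within a factor
$1+O(\sigma)$ of uniform. The edges in $W$ are those of the Poisson process with length at
most $\epsilon r$. For small $\sigma$ the cube $B(u,K_1|u-v|)$ lies in $W$ and is too small to
contain a longer edge. Taking $\sigma$ and then $\sigma'$ small, (G3) has conditional
probability at least $0.99$, by Lemma \ref{basic} and Corollary \ref{exit}. The event (G1)
depends on other edges. This proves parts 1 and 2.

An excursion of $\gamma$ into the zone starts and ends in the shells. Any two points of the
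shells are within distance $(2C_1+1)\lambda(r)+Cr^\alpha$, so the excursion costs at most
$(2C_1+2)\lambda(r)$. If it starts with one of the two long edges, then by thickness it can
leave $W$ only by the other one, and it is a passage. If not, then by thickness it stays in
one wall. So $\gamma$ changes sides only by a passage, and it can make at most one. \qed

\section{Dilations}\label{s:dil}

Let $\tau>0$. For a path $\gamma$ let $S(\gamma)$ be the length walked plus $\alpha$ times the
sum of the random parts $\tau|e|^\alpha U_z$ of its tolls. Then $0\le S(\gamma)\le|\gamma|$, and
$S(\gamma)$ is the derivative of the cost of the dilated path $\rho\gamma$ at $\rho=1$.
For a cube $Q$ put
\[
H(Q,s)=\sup\big\{\,\big|S(\gamma)-s|\gamma|\big|:\ \gamma\mbox{ is a geodesic of }Q\big\}.
\]
For $x,y\in Q$ let $f(\rho)=D_{\rho Q}(\rho x,\rho y)$, computed in the dilated process
$\rho\omega$. Locally $f$ is a minimum of finitely many smooth functions. Hence for almost
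every $\rho$
\begin{equation}\label{deriv}
\Big|\frac{d}{d\rho}\,\rho^{-s}f(\rho)\Big|\le\rho^{-s-1}H(\rho Q,s),
\end{equation}
where $H$ is also computed in $\rho\omega$. So the metric is almost self-similar if
$S(\gamma)/|\gamma|$ is almost constant.

\subsection{A law of large numbers along geodesics}\label{ss:lln}

\begin{prop}\label{lln}
If all scales in $[r_0,n]$ are regular, there is $s_n\in[0,1]$ such that
$\E H(Q,s_n)\le Cn^{-c}\lambda(n)$ for all cubes $Q$ with side in $[n/M_0,12n]$.
\end{prop}

We will show that a geodesic is almost entirely covered by cores on which
$S(\gamma)/|\gamma|$ is at most $s_n$, and also by cores on which it is at least $s_n$.
Using independence across annuli to treat all points at once is an idea from the study of
Liouville quantum gravity metrics \cite{GM}.

\medskip
\proof We may assume that $n$ is large. Fix a small $\eta>0$ and let
$I=\{i:n^{1/2}\le8^i\le n^{1-\eta}\}$. Because of the marks, all cores of a gate almost surely
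use the same edges, so they have the same ratio $S(\gamma)/|\gamma|$. Let $m_i$ be a median of
this ratio for a gate at scale $8^i$, and let $s_n$ be a median of the numbers $m_i$,
$i\in I$.

We bound $S(\gamma)-s_n|\gamma|$ from above. Call a gate \emph{low} if its ratio is at most
$s_n$. The set $I^-=\{i\in I:m_i\le s_n\}$ contains half of $I$, and Lemma \ref{many} applies
to low gates at these scales.

\medskip\noindent{\it Step 1: good scales.}
Fix $x\in Q$. Spans and steep edges are now taken with respect to $x$, and $\Gamma$ is given by
(\ref{steep}) with $g=d-\eta$. Call $i\in I$ \emph{good} if, with $r=8^i$:
\begin{itemize}
\item[(a)] $N_i\le1$.
\item[(b)] Any two points of $Q\cap B(x,8\Gamma r)$ are within $D_Q$-distance $C_2\lambda(r)$.
\item[(c)] Every path in $A(x,r)$ with edges of length at most $\epsilon_1r$ and ends at least
$r$ apart costs more than $C_2\lambda(r)$.
\item[(d)] Let $e$ be any edge longer than $\epsilon_1r$, with endpoints in $Q$ and span
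contained in $[r/\Gamma,6\Gamma r]$. Then in $\omega\setminus\{e\}$ each endpoint $z$ of $e$ has
a low gate at some scale $r'\in[8^{-K}r,8^{-K_0}r]$, with $B(z,6r')\subset Q$.
\end{itemize}
We choose the constants $C_2,\epsilon_1,K_0,K$ in this order.

For (b), divide $Q$ into equal cubes with side between $8^i/4$ and $8^i/2$. Let $Y_i$ be the
sum of the diameters of those which meet $\{8^i\le\|\cdot-x\|\le8^{i+1}\}$. For $i=\min I$ take
all those which meet $B(x,8^{i+1})$. The distances in (b) are at most
$\sum_{i'\le i+C}Y_{i'}$. The variables $Y_i/\lambda(8^i)$ are $1$-dependent and have
exponential tails. So their sum over $\min I\le i\le\max I+C$ is at most $C|I|$ with
probability $1-n^{-d}$. Since $\lambda(8^i)$ grows geometrically, (b) then fails for at most
$\eta|I|$ indices if $C_2$ is large.

Let $q>0$ be small. By Lemma \ref{basic}, (c) fails with probability at most $q$ if
$\epsilon_1$ is small. The mean number of edges in (d) is then bounded. By the Mecke formula
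and Lemma \ref{many} there is a large $K_0$ such that (d) fails with probability at most $q$
whenever $[i-K,i)$ contains $2K_0$ elements of $I^-$. Let $I^*$ be the set of $i\in I^-$ with
this property. Among any $K$ consecutive integers at most $2K_0$ belong to
$I^-\setminus I^*$. So $|I^*|\ge(1/2-\eta)|I|$ if $K$ is large.

Conditions (c) and (d) depend only on edges with an endpoint in
$\{r/(2\Gamma)\le\|\cdot-x\|\le7\Gamma r\}$. Each edge is therefore relevant to at most
$C(\Gamma)$ indices. By the generalized H\"older inequality \cite{Fi}, the probability that
(c) or (d) fails at each of $k$ given indices of $I^*$ is at most $(2q)^{k/C(\Gamma)}$. If $q$
is small then, with probability $1-n^{-d}$, they fail for at most $\eta|I|$ indices of $I^*$.

Call $x$ \emph{bad} if it has fewer than $\eta|I|$ good indices. Outside the two exceptional
events above, this forces (a) to fail $(1/2-4\eta)|I|$ times, so that
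$\sum_IN_i\ge(1-8\eta)|I|$. We have $8^{|I|}=\Theta(n^{1/2-\eta})$. So (\ref{steep}) gives, for
small $\eta$,
\[
\pr\{x\mbox{ is bad}\}\le Cn^{-d/2+\kappa/4}.
\]
Divide $Q$ into cells with side between $\sqrt n/2$ and $\sqrt n$, and call a cell bad if its
center is bad. With probability $1-Cn^{-c}$ there are at most $n^{\kappa/3}$ bad cells, every
cell has diameter at most $Cn^{-\kappa/2}\lambda(n)\log n$, and $Q$ has diameter at most
$C\lambda(n)\log n$. We work on this event.

\medskip\noindent{\it Step 2: finding cores.}
Parametrize a geodesic $\gamma$ of $Q$ by cost, so that it waits at $z$ while paying $t_z$.
Every toll is $O(n^\alpha)$, which is $o(\lambda(\sqrt n))$. Discard the times spent in bad
cells and the times within $C\lambda(n^{1-\eta})$ of the two ends. Their measure is at most
$Cn^{-c}\lambda(n)$.

Let $t$ be a remaining time. Let $x$ be the center of the cell of $\gamma(t)$, let $i$ be good
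for $x$, and put $r=8^i$. By (b), both ends of $\gamma$ lie outside $B(x,8\Gamma r)$. By (a),
one of the two halves of $\gamma$ which start at $\gamma(t)$ uses no steep edge whose span meets
$[r,6r]$. Follow this half until it leaves $B(x,6r)$. By (b) this costs at most
$C_2\lambda(r)$. So by (c) it uses an edge $e$ longer than $\epsilon_1r$ whose span meets
$[r,6r]$, and (d) applies to $e$.

The part of this half after $e$ is a geodesic in $\omega\setminus\{e\}$. By Lemma \ref{gate}
it contains the core of a low gate. This core costs at least $c\lambda(r)$, and by (b) it is
traversed within time $C\lambda(r)$ of $t$.

\medskip\noindent{\it Step 3: the cores cover almost everything.}
Let $O$ be the union of the open time intervals of all cores found in this way. A core at
scale $r'$ is a maximal piece of $\gamma$ without edges longer than $\epsilon r'$. So any two
cores are nested or disjoint, and $O$ is a disjoint union of them. Writing $|\cdot|$ also for
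Lebesgue measure, we get
\[
S(\gamma)\le s_n|O|+(|\gamma|-|O|).
\]

Let $E$ be the set of remaining times outside $O$. We bound $|E|$ by the argument of Koskela
and Rohde \cite{KR} for mean porous sets. Split $O$ into Whitney intervals $V$, and let
$\psi=\sum_V1_{C_3V}$, where $C_3V$ is the concentric interval $C_3$ times as long. For
$t\in E$, each good index $i$ gives a Whitney interval of length $\Theta(\lambda(8^i))$ within
distance $C\lambda(8^i)$ of $t$. So $\psi\ge c\log n$ on $E$ if $C_3$ is large.

For $\phi\ge0$ with maximal function $\phi^*$ we have $\int\psi\phi\le C\int_O\phi^*$. By duality
and the maximal inequality, $\|\psi\|_{L^p}\le Cp|O|^{1/p}$ for $p\ge2$. Taking for $p$ a small
multiple of $\log n$ gives $|E|\le n^{-c}|\gamma|$.

Thus $S(\gamma)\le s_n|\gamma|+Cn^{-c}\lambda(n)$ for all geodesics, with probability
$1-Cn^{-c}$. The same argument for gates with ratio at least $s_n$ gives the matching lower
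bound. On the exceptional event we bound $H$ by the diameter of $Q$ and use the
Cauchy--Schwarz inequality. \qed

\subsection{Uniformity in $\beta$}

\begin{prop}\label{selfsim}
There are $\tau>0$ and an open interval ${\cal J}\ni\beta_0$ such that for $\beta\in\cal J$ all
scales $r\ge r_0$ are regular. With $\theta=\theta(\beta)$ we have $\kappa\le\theta\le1-\kappa$
and, for all $r\ge1$,
\[
\lambda(r)=\Theta(r^\theta),\qquad \E H(Q_r,\theta)\le Cr^{\theta-c}.
\]
\end{prop}

\proof Let $n_0$ be large. In a bounded region the law of the edges is continuous in $\beta$
in total variation, and costs are continuous in $\tau$. By Lemma \ref{start}, all scales in
$[r_0,n_0]$ are $2$-regular for $(\beta,\tau)$ close to $(\beta_0,0)$.

Suppose that all scales in $[r_0,n]$ are regular, where $n=2^in_0$. Let $Y(r)$ be one of
$\Delta(r)$, $\Delta(r/M_0)$, $X(r)$, computed in $r\omega$. Define $a(n_0)=\lambda(n_0)$ and
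$a(r)=a(n)(r/n)^{s_n}$ for $r\in[n,2n]$. By (\ref{deriv}) and Proposition \ref{lln},
\begin{equation}\label{step}
\E\Big|\frac{Y(r)}{a(r)}-\frac{Y(n)}{a(n)}\Big|\le Cn^{-c}\,\frac{\lambda(n)}{a(n)},
\qquad n\le r\le2n.
\end{equation}
For $X(r)$ we used that it is a minimum of distances in $B(0,3r)$ with the long edges removed.
Removing them is the same as conditioning on an event of probability at least $c$.

Taking $Y=\Delta$ in (\ref{step}) at the current and earlier steps gives
$\lambda(r)/a(r)=1+O(n_0^{-c})$. Summing (\ref{step}) then shows that $Y(r)/\lambda(r)$ is within
$Cn_0^{-c}$ of $Y(n_0)/\lambda(n_0)$ in $L^1$. The constants do not depend on $n_0$. Since $n_0$ is
$2$-regular, all $r\le2n$ are regular if $n_0$ was chosen large. By induction all scales
$r\ge r_0$ are regular.

Apply Proposition \ref{lln} for $n$ and for $2n$ to the same cube $Q_n$. This gives
$|s_n-s_{2n}|\le Cn^{-c}$. So along $n=2^in_0$ we have $s_n=s+O(n^{-c})$ for some $s$. Hence
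$\lambda(r)=\Theta(r^s)$ and $\E H(Q_r,s)\le Cr^{s-c}$. By Lemma \ref{basic},
$\kappa\le s\le1-\kappa$.

It remains to identify $s$. By (F2), $s\ge\theta(\beta)$. For the converse, divide $Q_{n^2}$ into
cubes of side $n$. With probability tending to one each of them has diameter $O(n^s\log n)$,
and by (F1) the coarse graph has diameter at most $n^{\theta(\beta)}\log n$. Tolls are
$O(n^{2\alpha})=O(n^s)$. But $\Delta(n^2)\ge cn^{2s}$ with probability at least $c$. So
$2s\le s+\theta(\beta)$. \qed

We fix this $\tau$ and take $\beta\in\cal J$ from now on. By (\ref{deriv}), for a fixed cube $Q$
and $x,y\in Q$ there is a random variable $Z$ with
\begin{equation}\label{rate}
\E\big|r^{-\theta}D_{rQ}(rx,ry)-Z\big|\le C(Q)\,r^{-c_0},\qquad r\ge1.
\end{equation}
Here the distance is computed in $r\omega$, and $0<c_0\le\kappa/2$ is a constant. In particular
\begin{equation}\label{mean}
p(\beta,r):=\E_\beta D_{Q_r}(0,r\1)=\Lambda(\beta)\,r^{\theta(\beta)}\big(1+O(r^{-c_0})\big),
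\end{equation}
where $\Lambda(\beta)=\Theta(1)$ by Corollary \ref{exit}. Changing $\beta$ by $\delta$ changes
$p(\beta,r)$ by at most $C\delta r^{d+1}$. Using (\ref{mean}) at $r=\delta^{-1/(2d+2)}$ and at
$2r$, we find that $\theta$ and $\Lambda$ are H\"older continuous on $\cal J$.

\section{Comparing the laws of two metrics}\label{s:dev}

A small change of $\beta$ changes distances by a small relative amount. We need a much stronger
comparison, of total variation type. It comes from the randomness hidden in the gates.

We will also use \emph{rounded} costs, denoted by a superscript $h$. We work inside $Q_N$ for
a large $N$ and put $h=N^{-d-1}$. Each toll, and the length of each maximal walk, is rounded
up to a multiple of $h$. If $U\subset Q_N$ is a connected union of unit lattice cubes, then
$D_U\le\sqrt d\,N^d$. Each jump costs at least $1$, so $D_U\le D^h_U\le D_U+1$. Thus part 3 of
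Lemma \ref{gate} applies to rounded geodesics.

\subsection{A hidden toll}

Let $U$ be as above and let $B(z,R)\subset U$. Suppose that the edges of $U$ are of two kinds.
There are finitely many edges with fixed positions and no endpoint in $B(z,R)$. The others are
the Poisson edges in some deterministic set of pairs which includes all pairs inside $B(z,R)$.
Let $t_z$ be an independent toll of an edge of length at least $R$.

Let $\Xi_z$ be $t_z$ plus the sum of the least passage costs of all gates of $z$ at scales
$8^i\le R/6$. Condition on the set of these scales and on everything except $t_z$ and the
contents of these gates. The contents are then independent, with the laws described in
Lemma \ref{gate}. By part 3 of that lemma, for $x,y\in U\setminus B(z,R)$,
\begin{equation}\label{hidden}
D_U(x,y)\quad\mbox{and}\quad t_z+D_U(z,y)-\Xi_z\quad\mbox{are determined by the conditioning.}
\end{equation}
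Let $\mu_z$ be the conditional law of $\Xi_z$. It depends only on the edges with an endpoint in
$B(z,R)$. For several points with disjoint cubes $B(z,R)$ this can be done simultaneously, and
the variables $\Xi_z$ are conditionally independent.

\begin{lemma}\label{smooth}
For all real $s$,
\[
\E\|\mu_z-\mu_z(\cdot-s)\|\le CR^{-c}+C(|s|/R^\theta)^c.
\]
The same bound and {\rm(\ref{hidden})} hold for rounded costs and $s\in h\Z$.
\end{lemma}

\proof In the rounded case we add to $t_z$ an independent uniform variable on $[0,h]$. This does
not change the left side. Let $G_y$ be the centered Gaussian law with variance $y^2$.

Consider one gate at scale $r$, and the variable $\xi$ of Lemma \ref{gate}. Condition on the
direction of $v-u$ and let $\rho=|v-u|$. By (\ref{rate}), $\xi$ is within Wasserstein distance
$Cr^{\theta-c_0}$ of $\rho^\theta Z$, where $Z$ is independent of $\rho$. The density of $\rho$ is
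unimodal and $O(1/r)$. By Corollary \ref{exit}, we have $\rho\ge cr$ and $Z\ge c$ with probability
at least $0.95$. On this event $\rho^\theta Z$ has a density whose variation is at most
$Cr^{-\theta}$.

The passage cost differs from $D_W(u,v)$ by $O(r^\alpha)$. Convolution with $G_y$ turns a
Wasserstein distance $\varepsilon$ into a total variation norm at most $\varepsilon/y$. So the
conditional law $\nu$ of the passage cost satisfies, for $y\ge Cr^{\theta-c_0}$,
\[
\nu*G_y=f+e,\qquad\|e\|\le1/2,
\]
where $f$ is a density of variation at most $Cr^{-\theta}$.

Now take $k$ gates at scales in $[r',r'']$, and let $y\ge C\sqrt k\,(r'')^{\theta-c_0}$. Write
$G_y$ as the $k$-fold convolution of $G_{y/\sqrt k}$. With products denoting convolutions,
\[
\prod_{i\le k}(f_i+e_i)=\prod_{i\le k}e_i+\sum_{i\le k}\Big(\prod_{l<i}e_l\Big)f_i\prod_{l>i}(f_l+e_l).
\]
Hence $\mu_z*G_y$ is within $2^{-k}$ of a function of variation at most $C(r')^{-\theta}$.

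For $1\le y\le R^\theta$ put $m=\min(y,R^\theta/y)^{c_0/4}$, and use the gates with
$ym\le r^\theta\le ym^2$. For large $m$ these scales satisfy $r\le R/6$ and
$r^{\theta-c_0}\le y^{1-c_0/2}$. There are $\Theta(\log m)$ of them. By Lemma \ref{many} we have
$k\ge c\log m$ except with probability $Cm^{-c}$. (Omitting Poisson edges which are not inside
$B(z,R)$ can only make more scales clear.) So shifting $\mu_z*G_y$ by at most $2y$, or convolving
it with $G_y$, changes it by at most $Cm^{-c}$ in expected norm. For bounded $m$ this is trivial.

We may assume that $|s|\le R^\theta$. Since $G_y*G_y=G_{\sqrt2y}$, we can sum the last bound over a
geometric sequence of values of $y$ from $R^{\alpha/2}$ to about $\max(|s|,R^{\alpha/2})$, and shift
by $s$ at the last one. Finally $\|\mu_z-\mu_z*G_{R^{\alpha/2}}\|\le CR^{-\alpha/2}$, because $t_z$
has a density of variation $O(R^{-\alpha})$. \qed

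\subsection{Devices}

The hidden tolls smooth a matrix of distances in only a few directions. This is enough if the
matrix is examined only through Dijkstra's algorithm. We measure the difference of two laws by
how well an adaptive observer can tell them apart, as is done for random systems in cryptography
\cite{Ma}.

Let $T$ be a finite set of \emph{ports}. Let $A$ be a matrix with entries
$A_{aa'}\in\{h,2h,\ldots,\infty\}$ for distinct $a,a'\in T$. The \emph{device} with matrix $A$
runs at the times $t=0,h,2h,\ldots,2dN$. At the start all ports are open. At time $t$, first each
open port $a'$ \emph{fires} and closes if some port $a$ accepted an input at time $t-A_{aa'}$.
Then inputs arrive at a set $i_t$ of ports. Those of them which are open accept the input and
close. Let $o_t$ be the set of ports which fire at time $t$.

For a random matrix $A$, the \emph{kernel} $\Phi(o|i)$ is the probability of the output sequence
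$o$ under the input sequence $i$. For any real function $\Phi$ of $o$ and $i$ define
\[
\|\Phi\|=\sum_{o_0}\max_{i_0}\sum_{o_h}\max_{i_h}\cdots|\Phi(o|i)|.
\]
This is the maximum of $\sum_o|\Phi(o|i(o))|$ over all \emph{strategies}, which choose $i_t$ as a
function of the outputs up to time $t$. It is a norm, and every kernel has norm $1$.

Several devices can be \emph{wired} by pairing some ports of different devices. A firing at one
port of a pair is an input, at the same time, at the other. If each matrix satisfies the triangle
inequality, the wired system runs Dijkstra's algorithm. At its unpaired ports it then acts as the
device whose matrix consists of the shortest path lengths in the whole system.

For independent matrices, the kernel $\Psi(\Phi_1,\ldots,\Phi_n)$ of the wired system is the sum of
$\prod_k\Phi_k(o^k|i^k)$ over the outputs at the paired ports. This formula is multilinear, and for
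arbitrary functions $\Phi_k$
\begin{equation}\label{product}
\|\Psi(\Phi_1,\ldots,\Phi_n)\|\le\prod_k\|\Phi_k\|.
\end{equation}
To see this, fix a strategy, so that each $i^k_t$ is a function of all the outputs up to time $t$.
At the last time, bound each factor $|\Phi_k|$ by its maximum over $i_t^k$. The sum over the outputs
at that time then factorizes. Repeat this backwards in time.

\begin{lemma}\label{hybrid}
Let $A,A'$ be fixed finite matrices whose entries differ by at most $y_2$. Let $V_a$, $a\in T$, be
independent and uniform on $\{h,2h,\ldots,y_1\}$. Then the kernels of the matrices
$A_{aa'}+V_a+V_{a'}$ and $A'_{aa'}+V_a+V_{a'}$ differ in norm by at most $3|T|y_2/y_1$.
\end{lemma}

\proof We change one column at a time, so assume that $A$ and $A'$ differ only in column $a'$. Fix a
strategy and all $V_a$ with $a\ne a'$. Run the device with $a'$ forbidden to fire, until the time $t$
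of the first input at $a'$ (or the final time). Let $m$ be the minimum of $s_a+V_a+A_{aa'}$ over the
ports $a$ which accepted an input at a time $s_a<t$. Define $m'$ from $A'$ in the same way. If there
are no such ports, the two devices act identically. Otherwise $|m-m'|\le y_2$.

If $m+V_{a'}\le t$, then $a'$ fires at time $m+V_{a'}$, and the whole output is a function of this
time. If not, the output is a function of $V_{a'}$. Both functions are the same for $A$ and $A'$. So
the first case contributes at most $2y_2/y_1$ to the norm, and the second at most $y_2/y_1$. \qed

\section{Localization of geodesics}\label{s:loc}

\subsection{Blocks}

Let $[b,b+\delta]\subset\cal J$ with $\delta$ small, let $\beta$ range over this interval, and put
$L=\log(1/\delta)$. Let $M$ be the smallest power of $2$ exceeding $\delta^{-\zeta}$, and let
$r_j=M^j$ and $N=r_J$. We use the levels $j_0\le j\le J$. The large constant $j_0$ and the small
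constant $\zeta$ are fixed in Lemma \ref{stable}. They do not depend on $J$, which is an arbitrary
fixed integer.

The letter $P$ stands for a power of $L$. Its exponent may depend on $J$ and may change from line to
line. A quantity is \emph{negligible} if it is $O(\delta^K)$ for every $K$. All bounds are uniform in
$b$, and hold for $\delta$ small enough in terms of $J$ and $K$. We write $\theta=\theta(b)$. By H\"older
continuity, $\ell^{\theta(\beta)}=\Theta(\ell^\theta)$ for $1\le\ell\le N$.

Let $\cal T$ be the event that the following hold in $Q_N$ for all powers of two $1\le\ell\le N$. An
$\ell$-cube is a cube of the grid $\ell\Z^d$.
\begin{itemize}
\item[(T1)] Every $\ell$-cube has diameter at most $P\ell^\theta$.
\item[(T2)] For $k\ge P$, a path with edges of length at most $\ell$ and ends $k\ell$ apart costs at
least $ck\ell^\theta$.
\item[(T3)] For $t\ge1$, a path of cost at most $t\ell^\theta$ uses at most $Pt$ edges longer than $\ell$
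and meets at most $Pt$ of the $\ell$-cubes.
\item[(T4)] Every $\ell$-cube contains at most $P$ endpoints of edges longer than $\ell$.
\end{itemize}

For suitable powers $P$, each property fails with probability at most $e^{-2L^3}/4$. For (T1) and (T2)
this is Lemma \ref{basic}, and (T4) is a Poisson tail bound.

For (T3), call a path cheap if its edges have length at most $\ell$ and it costs at most $t_0\ell^\theta$.
By Corollary \ref{exit} and part 3 of Lemma \ref{basic}, the mean volume reached from a point by cheap
paths is at most $\eta\ell^d$, where $\eta\to0$ as $t_0\to0$. Consider sequences of $m$ distinct edges
longer than $\ell$, joined in order by edge-disjoint cheap paths. By the Mecke formula and the BK inequality
for Poisson processes \cite{vdB}, their mean number is at most $CN^d(C\eta)^{m-1}$. Taking $t_0$ small and
$m=L^4$ gives the first claim. For the second, cut the stretches between the long edges into pieces of cost
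$O(\ell^\theta)$ and use (T2).

Let ${\cal F}_j$ be generated by the positions, without marks, of the edges in $Q_N$ longer than $r_{j-2}$.
These are always sampled with parameter $b$. Let $\pr^j_\beta$ be the law which keeps these positions and
samples the shorter edges with parameter $\beta$, with fresh marks on all edges. Property (T1) is increasing
in the set of edges, and the others are decreasing. Comparing with the parameters $b$ and $b+\delta$ and using
Markov's inequality, we get, outside an event of negligible probability,
\begin{equation}\label{typical}
\pr^j_\beta\{{\cal T}\mbox{ fails}\}\le e^{-L^3}\qquad\mbox{for all }j\mbox{ and }\beta.
\end{equation}
We assume (\ref{typical}) below.

Let $U$ be a connected union of $r_j$-cubes. By (T1),
\begin{equation}\label{local}
D_U(x,y)\le P(1+\|x-y\|)^\theta\qquad\mbox{for }x,y\in U,\ \|x-y\|<r_j,
\end{equation}
by a path inside two touching grid cubes of side $O(1+\|x-y\|)$. Compare this with (T2) and recall that
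$\theta\le1-\kappa$. We obtain a fixed power $P_0$ of $L$ such that, on $\cal T$, a piece of a rounded geodesic
of $U$ with no edge longer than $r_{j-1}$ stays within $P_0r_{j-1}$ of its starting point.

We now define \emph{blocks}. A block of level $j$ is a connected union $U$ of $r_j$-cubes together with a set
of ports, both ${\cal F}_j$-measurable. Its matrix is
\[
A_{aa'}=t^h_a+D^h_U(a,a')+t^h_{a'},
\]
and $\Phi_\beta$ is the kernel of this matrix under $\pr^j_\beta$. The only block of level $J$ is $Q_N$, with the
ports $0$ and $N\1$ and no tolls at these two ports.

Given a block $U$ of level $j>j_0$, call an edge in $U$ \emph{long} if it is longer than $r_{j-1}$. A long edge is
\emph{active} if, for some $\beta$ and some two ports, it lies on a rounded geodesic of $U$ between these ports
with $\pr_\beta^{j-1}$-probability greater than $e^{-L^2}$. Let $U'$ be the union of the $r_{j-1}$-cubes of $U$
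within distance $P_0r_{j-1}$ of a port or of an endpoint of an active edge.

The components of $U'$ are the \emph{children} of $U$. They are blocks of level $j-1$. Their ports are the ports
of $U$ and the endpoints of the edges between different components. These edges are long, and we wire the children
along them. Under $\pr^{j-1}_\beta$ the children are independent. Also, except with negligible probability, all
rounded geodesics between ports of $U$ lie in $U'$. Let $\Phi'_\beta$ be the kernel of $U$ under
$\pr^{j-1}_\beta$, and let $\Phi_{1,\beta},\ldots,\Phi_{n,\beta}$ be the kernels of the children. We conclude that
\begin{equation}\label{glue}
\sup_\beta\|\Phi'_\beta-\Psi(\Phi_{1,\beta},\ldots,\Phi_{n,\beta})\|\quad\mbox{is negligible.}
\end{equation}

\subsection{Blocks are small}

\begin{prop}\label{small}
Except with negligible probability, every block of level $j$ consists of at most $P$ cubes of side $r_j$ and has
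at most $P$ ports.
\end{prop}

The reason is that paths which are almost geodesics form a set of dimension $\theta<1$, and such a set cannot have
large connected pieces. We need two lemmas.

Let $U$ be a connected union of at most $P$ cubes of side $r_j$. On $\cal T$ its diameter is at most $Pr_j^\theta$.
Put
\[
r=r_{j-1},\qquad y=(rM^{-1/4})^\theta .
\]
A \emph{route} is defined like a path, except that only the long edges are required to be distinct. For $a,a'\in U$
and a long edge $e$, let $F_e$ be the least cost of a route in $U$ from $a$ to $a'$ which uses $e$. We choose a
minimizer whose two halves, before and after $e$, are paths.

\begin{lemma}\label{conc}
Let $Y$ be $D_U(a,a')$ or $F_e$, and let $s\le Pr_j^\theta$.
\begin{enumerate}
\item $\pr^{j-1}_\beta\{Y\le s,\ {\cal T}\}\;\pr^{j-1}_\beta\{Y\ge s+y/5,\ {\cal T}\}\le\exp(-M^c)$.
\item In the monotone coupling of $\pr^{j-1}_b$ and $\pr^{j-1}_\beta$, the probability that $Y_\beta\le s$ and
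$Y_b>Y_\beta+\delta^{1/2}r_j^\theta$ is at most $P\delta^{1/2}$. For $Y=D_U(a,a')$ the same holds for $\pr^j_b$
and $\pr^j_\beta$.
\end{enumerate}
\end{lemma}

\proof We view $\pr^{j-1}_\beta$ as a product measure. The marks of each fixed edge form one coordinate. For each
$r_{j-3}$-cube, the random edges whose lexicographically first endpoint lies in it form another.

Let $\omega$ belong to the first event in part 1. By (T3) its minimizer depends on at most $PM^{3\theta}$
coordinates. Suppose that $\omega'$ belongs to the second event and differs from $\omega$ in $k$ of them. Going along
each half of the minimizer, we use (\ref{local}) to bypass in $\omega'$ the stretch from the first to the last edge of
each changed cube. A changed mark of a fixed edge costs at most $(Pr_j)^\alpha\le r_{j-3}^\theta$. Hence
$y/5\le kPr_{j-3}^\theta$, that is, $k\ge M^{7\theta/4}/P$.

So the convex distance from $\omega$ to the second event is at least $M^{\theta/4}/P$. By Talagrand's inequality
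\cite{Ta}, if every point of one event is at convex distance at least $t$ from another, the product of their
probabilities is at most $e^{-t^2/4}$. This proves part 1.

For part 2, sample with parameter $\beta$ and delete each random edge with probability $1-b/\beta\le C\delta$. On
$\cal T$, a deleted edge $e'$ of the minimizer can be bypassed at cost $P|e'|^\theta$, by (\ref{local}). By (T3) the sum
of $|e'|^\theta$ over the minimizer is at most $Pr_j^\theta$. Now apply Markov's inequality. \qed

Call an endpoint $z$ of an edge longer than $\ell$ \emph{$(\ell,R)$-crowded} if $B(z,2R)$ contains another such
endpoint or meets the boundary of an $\ell$-cube.

\begin{lemma}\label{crowd}
Suppose that $k\ge1$, $k^{2d}R/\ell\le M^{-1/10}$ and $1\le q\le P$. The probability that a given cube of side $k\ell$
contains at least $4q$ crowded endpoints is at most $M^{-q/20}$.
\end{lemma}

\proof At least $2q$ edges have a crowded endpoint in the cube. Call two edges adjacent if they have endpoints within
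$2R$ of each other, one of them in the cube. Two-color a spanning forest of this graph. We find $q$ edges of one color,
each of which has an endpoint near the boundary of an $\ell$-cube or is adjacent to one of at most $q$ edges of the other
color. The mean number of such configurations is at most
\[
\sum_{p\le q}(Ck^d)^p\big(Ck^dR/\ell+Cq(R/\ell)^d\big)^q\le(Cqk^{2d}R/\ell)^q.
\]
\qed

\noindent{\it Proof of Proposition \ref{small}:}
By (T4) it suffices to bound the number of cubes. We assume the claim at level $j$ and prove it at level $j-1$. Call a
long edge $e$ \emph{almost used} for $(U,a,a')$ if $F_e\le D_U(a,a')+2y$.

\medskip\noindent{\it Step 1: active edges are almost used.}
Let $e$ be active because of $\beta,a,a'$, and let $s$ be a median of $D=D_U(a,a')$ under $\pr^{j-1}_\beta$. By part 1
of Lemma \ref{conc} and (\ref{typical}), $|D-s|\le y/5$ except with probability $2e^{-L^3}$. Since $F_e\le D+1$ with
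probability $e^{-L^2}$, part 1 gives $F_e\le s+2y/5+1$ with probability at least $3/4$.

By part 2, $F_e\le s+3y/5$ with $\pr^{j-1}_b$-probability at least $1/2$. By part 1 again, $F_e\le s+4y/5$ except with
negligible $\pr_b^{j-1}$-probability. By monotonicity the same is true of $D\ge s-y/5$.

So in the process with parameter $b$, except with negligible probability, every active edge satisfies $F_e\le D+y$. It is
then almost used even if we move $a,a'$ to nearby integer points of $U$.

\medskip\noindent{\it Step 2: few edges are almost used.}
Fix a deterministic $U$, integer points $a,a'\in U$, and a cube ${\bf B}$ of side $kr$ with corners in $r\Z^d$. There are
at most $e^P$ such choices. Here $k$ is a power of $L$ which is chosen last, and no $P$ below depends on it. We claim that,
except with negligible probability, for every choice ${\bf B}$ contains at most $Pk^\theta$ endpoints of almost used edges.
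The argument is a version of the isolation lemma of \cite{MVV}.

Let $R=rM^{-1/8}$. Let $\cal Z$ be the set of endpoints $z\in{\bf B}$ of long edges in $U$ such that $z$ is not
$(r,R)$-crowded and $B(z,R)$ contains neither $a$ nor $a'$. By Lemma \ref{crowd}, we may assume that for every choice this
omits at most $P$ endpoints. On $\cal T$ we have $|{\cal Z}|\le Pk^d$.

For an almost used $e$, let ${\cal Z}_e$ be the set of points of $\cal Z$ whose edges are used by the minimizer of $F_e$. By
(\ref{local}), the part of this route between its first and last visits to ${\bf B}$ costs at most $P(kr)^\theta$. So
$|{\cal Z}_e|\le Pk^\theta$ by (T3).

Take a minimal subfamily of the sets ${\cal Z}_e$ with the same union. Each of its members has a point which belongs to no
other member. Let $m$ be a large power of $L$. If the union has more than $mPk^\theta$ points, then by (T4) we can select
$m+1$ of these private points, $z_0,\ldots,z_m$, at mutual distances greater than $3r$. Let $f_i$ be the least cost of a
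route from $a$ to $a'$ which uses the edge of $z_i$ and the edge of no other $z_l$. All the $f_i$ lie within $2y$ of each
other.

We bound the probability of this for fixed $z_0,\ldots,z_m$, given the positions of the long edges. The least cost of a route
with a prescribed sequence of long edges is a sum of tolls and of distances in $U$ computed without long edges. Apply
(\ref{hidden}) to these distances at all the points $z_i$. We see that each $f_i-\Xi_{z_i}$ is determined by the conditioning.
So, given $\Xi_{z_0}$, each of $\Xi_{z_1},\ldots,\Xi_{z_m}$ must fall in a given interval of length $4y$.

The $\mu_{z_i}$-measure of such an interval is at most $\|\mu_{z_i}-\mu_{z_i}(\cdot-5y)\|$. By Lemma \ref{smooth} this has mean
at most $M^{-c}$. These norms are independent, because no edge of length at most $r$ touches two of the cubes $B(z_i,R)$.
Summing over $z_0,\ldots,z_m$ we get the bound $(Pk^d)^{m+1}M^{-cm}\le M^{-cm/2}$. If $m$ is a large enough power of $L$, this
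is still negligible after summing over the $e^P$ choices. The claim follows.

\medskip\noindent{\it Step 3.}
A block of level $j$ has at most $P$ pairs of ports. By Steps 1 and 2, each cube ${\bf B}$ contains at most $Pk^\theta$ of its
ports and endpoints of its active edges. If a component of $U'$ had two points $kr$ apart, some cube ${\bf B}$ would contain at
least $ck/P_0$ such points. Since $\theta\le1-\kappa$, this is impossible when $k$ is a large power of $L$. So every child has
at most $Ck^d$ cubes. \qed

\subsection{Most blocks are stable}

Call a block of level $j$ \emph{stable} if $\|\Phi_\beta-\Phi_b\|\le M^{-d-2}$ for all $\beta\in[b,b+\delta]$.

\begin{lemma}\label{stable}
Let $j_0$ be large and then $\zeta$ small, depending only on $d$ and $\beta_0$. For all $J$ and $K$ there is $q$ such that,
with probability at least $1-\delta^K$, every block has at most $q$ children which are not stable.
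\end{lemma}

\proof Assume the conclusion of Proposition \ref{small}. Consider a block of level $j$, and let $R=r_jM^{-6d-4}$. Suppose that
none of its ports is a corner of $Q_N$ or is $(r_{j-2},R)$-crowded. We show that the block is stable.

Under each $\pr^j_\beta$, Lemma \ref{smooth} applies at every port. Let $y_1$ be $R^\theta M^{-C_4}$ rounded to a multiple of
$h$. Choose $C_4$ and then $j_0$ so large that $y_1\ge M^{d+4}$ and the bound of Lemma \ref{smooth} is at most $M^{-d-3}$ for
$|s|\le y_1$. By (\ref{hidden}), adding the variables $V_a+V_{a'}$ of Lemma \ref{hybrid} to the matrix of the block changes its
law by at most $PM^{-d-3}$ in total variation. Its kernel changes by no more than this.

By part 2 of Lemma \ref{conc}, the matrices for $b$ and $\beta$ can be coupled to differ by at most
$y_2=\delta^{1/2}r_j^\theta+1$, except with probability $P\delta^{1/2}$. If $\zeta$ is small, then $y_2/y_1\le M^{-d-3}$. By
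Lemma \ref{hybrid}, $\|\Phi_\beta-\Phi_b\|\le PM^{-d-3}$. So the block is stable.

The children of a block of level $j+1$ lie in a grid-aligned cube of side $Pr_{j+1}$. Apply Lemma \ref{crowd} with
$\ell=r_{j-2}$ and $k=PM^3$, and sum over the at most $N^d$ positions of this cube. If $q$ is large in terms of $J$ and $K$, then
with probability $1-\delta^{K+1}$ no such cube contains $q-2$ crowded endpoints. \qed

We also take $\zeta$ so small that $r_{j_0}^d\le\delta^{-1/4}$.

\section{Polynomial approximation}\label{s:poly}

Say that a function of $\beta\in[b,b+\delta]$, with values in a normed space, is \emph{$(m,K)$-polynomial} if it is uniformly
within $\delta^K$ of a polynomial of degree at most $m$. At the cost of a factor depending on $m$, we can always use the
interpolation polynomial at $m+1$ equally spaced points. So these polynomials can be chosen measurably.

\begin{prop}\label{poly}
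For all $J$, all $j_0\le j\le J$ and all $K$ there is $m$ such that, for small $\delta$, with probability at least $1-\delta^K$
the kernels $\Phi_\beta$ of all blocks of level $j$ are $(m,K)$-polynomial.
\end{prop}

Before proving this we deduce the theorem. Both proofs use the following remark. Consider the edges in a set of pairs where their
mean number is $\beta v$, with $v\le\delta^{-1/3}$. If there are $k$ of them, the likelihood ratio of the parameters $\beta$ and
$b$ is
\begin{equation}\label{lr}
{\cal L}_\beta=(\beta/b)^ke^{-(\beta-b)v}.
\end{equation}
We have $\E_b{\cal L}_\beta^2\le2$. Except with negligible probability $k\le\delta^{-1/2}$. In that case ${\cal L}_\beta\le2$, and
${\cal L}_\beta$ is within $O_m(\delta^{m/2})$ of its Taylor polynomial of degree $m$.

\medskip\noindent{\it Proof of Theorem \ref{main}:}
Fix $K$, and choose $J$ so large that $N^{-c_0}\le\delta^{K+1}$. The mean of $D^h_{Q_N}(0,N\1)$ under $\pr^J_\beta$ is a linear
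functional, of norm $O(N)$, of the kernel of the top block. To obtain the unconditional mean, we multiply by the likelihood ratio
(\ref{lr}) of the edges longer than $r_{J-2}$ and take $\E_b$.

By Proposition \ref{poly}, and by the Cauchy--Schwarz inequality on the exceptional event, the function
$p^h(\beta,N)=\E_\beta D^h_{Q_N}(0,N\1)$ is $(m,K')$-polynomial for every $K'$ and a suitable $m$. Rounding changes the distance by
$O(hN)$, so (\ref{mean}) also holds for $p^h$. By (\ref{mean}) and the H\"older continuity of $\theta$ and $\Lambda$, we have
$p^h(\beta,N)/p^h(b,N)=1+O(\delta^c)$. Expanding the logarithm to a bounded order, we find that $\log p^h(\beta,N)$ is
$(m,K+1)$-polynomial for a suitable $m$.

The same holds with $MN$ in place of $N$. By (\ref{mean}),
\[
\theta(\beta)=\frac{\log p^h(\beta,MN)-\log p^h(\beta,N)}{\log M}+O(N^{-c_0}).
\]
So for every $K$ there is $m$ such that $\theta$ is $(m,K)$-polynomial on all intervals $[b,b+\delta]\subset\cal J$ with $\delta$
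small enough.

Let $\varphi$ be a smooth function supported in $[-1/2,1/2]$, with integral $1$ and with vanishing moments of orders $1,\ldots,m$.
Put $\varphi_\delta=\delta^{-1}\varphi(\cdot/\delta)$. Convolution with $\varphi_\delta-\varphi_{\delta/2}$ annihilates polynomials of
degree at most $m$. So the $l$-th derivative of $\theta*(\varphi_\delta-\varphi_{\delta/2})$ is $O_K(\delta^{K-l})$ on compact subsets
of $\cal J$, for $l<K$. Summing over $\delta=2^{-i}$ shows that $\theta\in C^{K-1}({\cal J})$. Since $K$ and $\beta_0$ are arbitrary,
the theorem follows. \qed

\noindent{\it Proof of Proposition \ref{poly}:}
We use induction on $j$, for all $K$ at once. We may assume (\ref{typical}) and the conclusion of Proposition \ref{small}.

In a block of level $j_0$ the mean number of random edges is at most $Pr_{j_0}^d\le P\delta^{-1/4}$. Its kernel is the average, under
$\pr^{j_0}_b$, of ${\cal L}_\beta$ times a kernel which does not depend on $\beta$. So the claim follows from the remark on (\ref{lr}).

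Now consider a block $U$ of level $j>j_0$. It has $n\le PM^d$ children. Fix a large $K'$, and take $q$ from Lemma \ref{stable} with
$K'$ in place of $K$. For each stable child write
\[
\Phi_{k,\beta}=\Phi_{k,b}+(\Phi_{k,\beta}-\Phi_{k,b}),
\]
and expand $\Psi(\Phi_{1,\beta},\ldots,\Phi_{n,\beta})$ by multilinearity. By (\ref{product}), the terms with more than $q'$ differences
have total norm at most
\[
\sum_{l>q'}(nM^{-d-2})^l\le M^{-q'}.
\]
We fix $q'$ so that this is at most $\delta^{K'+1}$.

There are at most $(n+1)^{q'}$ other terms. In each of them at most $q+q'$ arguments of $\Psi$ depend on $\beta$. By the induction
hypothesis, with probability $1-\delta^{K''}$ all these arguments are $(m,K'')$-polynomial, where $K''$ is as large as we wish. Replace
them by their polynomials, and use (\ref{product}) and (\ref{glue}). We obtain that, with probability $1-O(\delta^{K'})$, the kernels
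$\Phi'_\beta$ of all blocks of level $j$ are $((q+q')m,K')$-polynomial.

Finally,
\[
\Phi_\beta=\E_b[{\cal L}_\beta\Phi'_\beta\mid{\cal F}_j],
\]
where ${\cal L}_\beta$ is the likelihood ratio of the edges in $U$ with length in $(r_{j-3},r_{j-2}]$. Their mean number is at most
$PM^{3d}$, so the remark on (\ref{lr}) applies. Outside an event of probability $O(\delta^{K'})$, for all blocks of level $j$ the product
${\cal L}_\beta\Phi'_\beta$ is within $O(\delta^{K'})$ of a polynomial whose degree does not depend on $\delta$.

By Markov's inequality, except with probability $O(\delta^{K'/2})$, the conditional probability of that event given ${\cal F}_j$ is at most
$\delta^{K'/2}$. By the Cauchy--Schwarz inequality it then contributes $O(\delta^{K'/4})$ to $\Phi_\beta$, uniformly in $\beta$. Taking
$K'=4K+4$ completes the induction. \qed

\section{Concluding remarks and open questions}

We showed that the exponent of the diameter in long range percolation with $s=2d$ is a $C^\infty$ function of $\beta>0$ in every
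dimension. In dimension one, the exponent passes smoothly from the regime $\beta<1$ of \cite{CGS} to the regime $\beta>1$.

We did not find the value of $\theta$, and we do not know whether it is analytic. The degree of our polynomials is multiplied at each level,
so it grows much too fast in $K$ to give analyticity. Our constants are also not uniform as $\beta_0\to0$. It would be interesting to know
whether, for $d=1$, the expansion $1-\beta+o(\beta)$ of \cite{Ba2} continues to all orders.

The argument of Section \ref{s:poly} uses little about the model, and one may try it on other exponents which are not exactly solvable. One
candidate is the exponent of effective resistance for $d=1,s=2$. Another is the distance exponent of Liouville quantum gravity. There geodesics
are connected curves, and a replacement for Section \ref{s:loc} would be needed.

\end{document}
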